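\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\GG}{\mathbb{G}}

\title{Interval Exchanges Generate Groups of Intermediate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\GG$ be the group of interval exchange transformations. We prove that $\GG$ has subgroups of intermediate growth: three explicit involutions generate a group whose growth is superpolynomial and at most $\exp(Cn^{0.92})$. We also show that $\GG$ contains a simple group of intermediate growth, that continuum many intermediate growth types occur, and that they come arbitrarily close to exponential growth.

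In the opposite direction, we prove that every finitely presented subgroup of $\GG$ is virtually abelian or has exponential growth.
\end{abstract}

\maketitle

\section{Introduction}

Cut $[0,1)$ into finitely many half-open intervals and put the pieces back in some order. The resulting bijection is called an interval exchange transformation (IET). There is a rich theory of the dynamics of one such map, for which we refer to \cite{Viana}. Our subject is the group $\GG$ formed by all of them, and the growth of its subgroups.

\begin{defi}
Let $G$ be a group with a finite symmetric generating set. Its \textit{growth function} $\gamma(n)$ counts the elements which are products of at most $n$ generators. The growth is \textit{exponential} if $\lim \frac1n\log\gamma(n)>0$, \textit{polynomial} if $\gamma$ is bounded by a polynomial, and \textit{intermediate} otherwise. We write $\gamma\preceq\gamma'$ if there is an integer $s$ with $\gamma(n)\leq\gamma'(sn)$ for all $n$.
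\end{defi}

Much work has gone into deciding which groups embed in $\GG$; see \cite{Novak,DFG1,DFG2,JMMS} and the recent papers \cite{Gouezel,GL}. Subgroups of exponential growth are plentiful, and include lamplighter groups \cite{DFG2}. Novak proved that $\GG$ has no distorted cyclic subgroups \cite{Novak}, so its finitely generated nilpotent subgroups are virtually abelian. By Gromov's theorem \cite{Gromov}, the same is true of its subgroups of polynomial growth.

Whether anything lies between these two cases is a question recorded by Bernazzani \cite{Bernazzani} and by Le Boudec and Matte Bon \cite{LBMB}. The latter authors proved that no finitely generated weakly branch group embeds in $\GG$. This excludes the classical groups of intermediate growth, such as Grigorchuk's group \cite{Grigorchuk}. We answer the question with the following example.

\begin{defi}\label{defi:example}
Let $\theta=0.4746\ldots$ be the positive root of $\theta^4+2\theta=1$. Divide $[0,1)$ into consecutive intervals $A_1,A_2,A_3$ with lengths proportional to $1,\theta,\theta^2$. Divide each $A_i$ into six intervals with lengths proportional to
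$$\theta^3,\quad \theta^3,\quad \theta^3,\quad 1-\theta^3,\quad 1-\theta^3,\quad \theta^3.$$
Let $f$ be the IET which, inside each $A_i$, swaps the first interval with the third, the second with the sixth, and the fourth with the fifth. Let $b_i$ be the identity on $A_i$ and equal to $f$ elsewhere. Let $a(p)=p+\frac12 \pmod 1$.
\end{defi}

\begin{thm}\label{thm:main}
The group $\langle a,b_1,b_2\rangle\leq\GG$ has intermediate growth. Its growth function is at most $\exp(Cn^{0.92})$ for some constant $C$.
\end{thm}

This group belongs to a family with a wide range of growth functions. It also gives rise to a simple group.

\begin{thm}\label{thm:family}\leavevmode
\begin{enumerate}[(1)]
\item There are continuum many $3$-generated subgroups of $\GG$ of intermediate growth whose growth functions are pairwise incomparable under $\preceq$.
\item If $\varphi:\mathbb N\to\mathbb N$ satisfies $\frac1n\log\varphi(n)\to0$, then $\GG$ has a subgroup of intermediate growth with $\gamma(n)\geq\varphi(n)$ for all large $n$.
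\end{enumerate}
\end{thm}

\begin{thm}\label{thm:simple}
The group $\GG$ contains a finitely generated simple group of intermediate growth, with growth function at most $\exp(Cn^{0.92})$.
\end{thm}

It is a well-known problem whether a finitely presented group can have intermediate growth, and the results above suggest looking for one in $\GG$. Our last theorem shows that there is none.

\begin{thm}\label{thm:fp}
Let $G$ be a finitely generated subgroup of $\GG$ which is not virtually abelian. Then every finitely presented group which maps onto $G$ has exponential growth. In particular, a finitely presented subgroup of $\GG$ is virtually abelian or has exponential growth.
\end{thm}

The closest earlier work concerns groups acting on subshifts. Matte Bon \cite{MatteBon} found groups of intermediate growth in topological full groups of minimal subshifts, and Grigorchuk and Vorobets \cite{GV} did so for the Thue--Morse subshift. Nekrashevych \cite{Nek1} obtained the first simple groups of intermediate growth by breaking a generator of a dihedral group into pieces, as we break $f$ into the $b_i$. His estimates were improved by Bartholdi, Nekrashevych and Zheng \cite{BNZ}, and our upper bounds use their method of counting traverses.

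The method of \cite{Nek1,BNZ} relies on a ``purely non-Hausdorff'' singular point, whose stabilizer has nontrivial germs. A group of IETs has no such point, because an IET which fixes $p$ also fixes an interval $[p,p+\varepsilon)$. Our main construction gets around this. We choose the lengths so that the midpoints of symmetry of arbitrarily long orbit segments can be found in each of $A_1,A_2,A_3$, while the rest of the segment has the same itinerary in all three cases. The singular point then appears in a symbolic factor of the action. The lengths come from a renormalization scheme which extends that of the Arnoux--Yoccoz and Arnoux--Rauzy exchanges \cite{AY,AR}. The description of such exchanges as contours of trees \cite{CM} was a guide in finding it.

The renormalization is described in Section \ref{sec:renorm} and the upper bound in Section \ref{sec:count}. The theorems are proved in Sections \ref{sec:proofs}--\ref{sec:fp}.

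\section{Half-Turns and Renormalization}\label{sec:renorm}

In this section we construct our family of groups and describe their orbits.

All circles are oriented and all arcs are half-open. Let $E$ be a nonempty finite union of arcs in a circle. Closing up the gaps turns $E$ into a circle of length $|E|$. The rotation of this circle by $|E|/2$ is an involution $h_E$ of $E$, which we call its \textit{half-turn}. Since $h_E$ preserves length and cyclic order, the following hold for every nonempty finite union of arcs $E'\subseteq E$.
\begin{enumerate}
\item[(H1)] If $h_E(E')=E'$, then $h_E=h_{E'}$ on $E'$.
\item[(H2)] On $h_E(E')$, the map $h_Eh_{E'}h_E$ is the half-turn of $h_E(E')$.
\end{enumerate}

\begin{defi}\label{defi:config}
A \textit{configuration} is a circle $C$ divided into consecutive arcs $A_1,A_2,A_3$, together with arcs $Y_i\subset A_i$ such that $X_i=A_i\setminus Y_i$ consists of two arcs, one three times as long as the other. The \textit{sign} of $A_i$ is $+$ if the longer arc comes first, and $-$ otherwise.

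We put $a=h_C$. We let $f$ act on each of the six sets $X_i,Y_i$ by its half-turn, and we let $b_i$ be the identity on $A_i$ and $f$ elsewhere. Finally, $T=af$.
\end{defi}

A configuration is specified by six positive lengths $|X_i|,|Y_i|$ and three signs. Points of $X_i$ carry the \textit{letter} $x_i$ and points of $Y_i$ carry the letter $y_i$. In both cases we call $i$ the \textit{index}. The \textit{itinerary} of $p$ is the sequence of letters of the points $T^np$, $n\in\mathbb Z$.

\begin{defi}\label{defi:moves}
For $j=1,2,3$, the \textit{moves} $\sigma_j$ and $\tau_j$ are the substitutions
$$\sigma_j(y_j)=x_jx_jy_j,\qquad \tau_j(y_j)=y_j,\qquad \sigma_j(z)=\tau_j(z)=zy_j\quad\text{for letters }z\neq y_j.$$
A configuration $C$ is \textit{obtained from $\bar C$ by $\sigma_j$} if
$$|Y_j|=|\bar C|,\qquad |X_j|=|\bar X_j|+2|\bar Y_j|,$$
the sign of $A_j$ is opposite to that of $\bar A_j$, and the other lengths and signs agree. It is \textit{obtained from $\bar C$ by $\tau_j$} if $|Y_j|=|\bar C|$ and all other lengths and all signs agree.
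\end{defi}

The moves $\tau_j$ are Arnoux--Rauzy substitutions. The moves $\sigma_j$ are the new ingredient.

\begin{lem}\label{lem:renorm}
Suppose that $C$ is obtained from $\bar C$ by a move $\mu$. Then $\bar C$ can be identified with an arc of $C$ in such a way that
\begin{enumerate}[(1)]
\item the first return map of $T$ to $\bar C$ is $\bar T$, and every point of $C$ lies on one of the return paths;
\item a point which has the letter $z$ in $\bar C$ reads the word $\mu(z)$ in $C$ before it returns.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose first that $\mu=\sigma_j$. The two signs are symmetric, so assume that $\bar Y_j$ comes after the first quarter of $\bar X_j$. Cut $\bar C$ after the third quarter of $\bar X_j$ and insert three arcs $E_1,Y,E_2$ of lengths $|\bar Y_j|/2$, $|\bar C|$, $|\bar Y_j|/2$. The $j$th arc now looks like
$$\tfrac14\bar X_j\ \big|\ \bar Y_j\ \big|\ \tfrac12\bar X_j\ \big|\ E_1\ \big|\ Y\ \big|\ E_2\ \big|\ \tfrac14\bar X_j .$$
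Put $E=E_1\cup E_2$, $Y_j=Y$ and $X_j=\bar X_j\cup\bar Y_j\cup E$. The parts of $X_j$ before and after $Y$ have lengths $\frac34|\bar X_j|+\frac32|\bar Y_j|$ and $\frac14|\bar X_j|+\frac12|\bar Y_j|$. So the new configuration is $C$.

The circle $C$ consists of $\bar C,E_1,Y,E_2$, in this order. Hence $a$ swaps $\bar C$ with $Y$ and preserves $E$. In the circle $X_j$, the arcs $\bar Y_j$ and $E$ have the same length and are opposite to each other. Hence $f$ swaps them and preserves $\bar X_j$. From (H1) and (H2) we get
$$f=\bar f\ \text{ on }\bar C\setminus\bar Y_j,\qquad faf=\bar f\ \text{ on }\bar Y_j,\qquad afa=\bar a\ \text{ on }\bar C.$$
If $p\in\bar C\setminus\bar Y_j$, then $Tp=a\bar fp\in Y$ and $T^2p=\bar Tp$. If $p\in\bar Y_j\subset X_j$, then $Tp\in E\subset X_j$, $T^2p=a\bar fp\in Y$ and $T^3p=\bar Tp$. These paths cover $E$ and $Y$, which proves the lemma for $\sigma_j$.

Now suppose that $\mu=\tau_j$. Let $Z=\bar C\setminus\bar Y_j$. Insert an arc $Z'$ of length $|Z|$ at the midpoint of $\bar Y_j$, and put $Y_j=\bar Y_j\cup Z'$. This gives $C$. The map $a$ swaps $Z$ with $Z'$, and it equals $\bar f$ on $\bar Y_j$ by (H1). Since $a(Y_j)=\bar C$, we again have $afa=\bar a$ on $\bar C$. If $p\in Z$, then $Tp=a\bar fp\in Z'$ and $T^2p=\bar Tp$. If $p\in\bar Y_j$, then $Tp=(afa)(ap)=\bar Tp$. The paths of the first kind cover $Z'$.
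\end{proof}

Call a sequence of moves $\omega=(\mu_0,\mu_1,\dots)$ \textit{admissible} if each of $\sigma_1,\sigma_2,\sigma_3$ occurs in it infinitely often.

\begin{lem}\label{lem:exist}
For every admissible $\omega$ there are configurations $C_0,C_1,\dots$ such that $|C_0|=1$ and $C_k$ is obtained from $C_{k+1}$ by $\mu_k$. If $\omega=(\sigma_1,\sigma_2,\sigma_3,\sigma_1,\sigma_2,\sigma_3,\dots)$, they can be chosen so that $C_0$ gives the maps of Definition \ref{defi:example} and the six lengths of $C_k$ are, up to order, $\theta^k$ times those of $C_0$.
\end{lem}
\begin{proof}
Give $C_0$ three signs $+$. This determines all later signs. For each $N$, choose positive lengths at level $N$, compute the lengths at the earlier levels from Definition \ref{defi:moves}, and rescale so that the total at level $0$ is $1$. No length at level $k$ is smaller than the corresponding length at level $k+1$, so all lie in $[0,1]$. A diagonal limit gives nonnegative lengths at all levels which satisfy the required linear relations. The total at each level is positive, since otherwise it would vanish at level $0$. Thus $|Y_j|>0$ at every level $k$ with $\mu_k=\sigma_j$, and hence at all levels. The same reasoning then gives $|X_j|>0$.

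In Definition \ref{defi:example}, let $Y_i$ be the union of the fourth and fifth intervals of $A_i$. This is a configuration with
$$|Y_i|=\theta^i,\qquad |X_i|=\frac{2\theta^3}{1-\theta^3}\,|Y_i|,$$
since these numbers have the right ratios and add up to $(\theta+\theta^4)/(1-\theta)=1$. When $\mu_k=\sigma_j$, define $C_{k+1}$ by multiplying the lengths $|X_j|$ and $|Y_j|$ of $C_k$ by $\theta^3$. Then $|C_{k+1}|=\theta^{k+1}$, which is the length of $Y_j$ in $C_k$. Also $|X_j|=\theta^3|X_j|+2\theta^3|Y_j|$. These are the relations for $\sigma_j$.
\end{proof}

For each admissible $\omega$ we fix such a sequence and identify $C_0$ with $[0,1)$. Let $G_\omega\leq\GG$ be generated by $\Sigma_0=\{a,b_1,b_2,b_3\}$, and let $\gamma_\omega$ be its growth function. Note that $b_3=b_1b_2$. Unless another level is named, itineraries are those of $C_0$.

For a word $v$ and a move $\mu\in\{\sigma_j,\tau_j\}$, put $\hat\mu(v)=y_j\mu(v)$. Define
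$$\Phi_k=\mu_0\circ\cdots\circ\mu_{k-1},\qquad \Psi_k=\hat\mu_0\circ\cdots\circ\hat\mu_{k-1}.$$
Let $U_k$ be the image of the empty word under $\Psi_k$. Let $M_k\leq3^k$ be the greatest length of a word $\Phi_k(z)$ with $z$ a letter.

\begin{lem}\label{lem:words}
Let $\omega$ be admissible.
\begin{enumerate}[(1)]
\item The word $U_k$ is a palindrome and a proper prefix of $U_{k+1}$. We have $\Psi_k(v)=U_k\Phi_k(v)$ for every word $v$, and $\Psi_k(x_i)=U_kx_iU_k$ for $i=1,2,3$.
\item Every subword of length $2M_k$ of an itinerary contains $U_k$.
\item If each $\sigma_j$ occurs at least twice among $\mu_k,\dots,\mu_{l-1}$, then $U_l$ contains $\Psi_k(z)$ for every letter $z$. In particular, it contains all three words $U_kx_iU_k$.
\item The finite subwords of any itinerary are exactly the subwords of the $U_k$. The sequence of indices of $p,Tp,T^2p,\dots$ is not periodic for any $p$.
\end{enumerate}
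\end{lem}
\begin{proof}
(1) The word $\hat\mu(z_1\cdots z_n)$ has the form $y_jw_1y_j\cdots y_jw_ny_j$, where $w_t$ is a palindrome depending only on $z_t$. So $\hat\mu$ commutes with reversal, and $U_k$ is a palindrome. Let $\mu_k\in\{\sigma_j,\tau_j\}$. Assuming the formulas for $k$, we find
$$\Psi_{k+1}(v)=U_k\Phi_k(y_j)\Phi_{k+1}(v),\qquad \Phi_{k+1}(x_i)=\Phi_k(x_iy_j)=x_iU_k\Phi_k(y_j).$$
Thus $U_{k+1}=U_k\Phi_k(y_j)$, and the formulas hold for $k+1$.

(2) By Lemma \ref{lem:renorm}, an itinerary is a shift of the image under $\Phi_k$ of an itinerary $\zeta$ of $C_k$. For $\mu\in\{\sigma_j,\tau_j\}$, the image of every letter ends with $y_j$. By induction, an occurrence of $v$ in $\zeta$ therefore gives an occurrence of $\Psi_k(v)$ which ends where $\Phi_k(v)$ does. In particular, each block $\Phi_k(z)$ is immediately preceded by $U_k$. Since $|U_k|<M_k$, the claim follows.

(3) For $\mu\in\{\sigma_j,\tau_j\}$, the word $\hat\mu(v)$ contains $y_j$ and all letters of $v$. If $v$ contains $y_j$, then $\hat\sigma_j(v)$ contains $x_j$. Hence $U_l=\Psi_k(v)$ for a word $v$ in which all six letters occur. The maps $\hat\mu$ preserve the subword relation.

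(4) A subword of an itinerary of length at most $|U_k|$ lies in some $U_k\Phi_k(z)$, and so in some $U_l$. The converse is (2). Every forward itinerary contains $U_kx_1$ and $U_kx_2$ for all $k$, so its indices are not periodic.
\end{proof}

\section{Counting Discontinuities}\label{sec:count}

In this section we show that a long product of generators has few discontinuities, and we deduce a bound on growth.

Fix an admissible $\omega$. Join each $p\in[0,1)$ to $ap$ by an \textit{$a$-edge} and to $fp$ by an \textit{$f$-edge}. The maps $a$ and $f$ have no fixed points and $T$ has no periodic points, so each component of this graph is a bi-infinite line. The two ends of an $f$-edge have the same letter. Reading these letters along a line, in either direction, gives an itinerary.

Let $\Sigma\subset\GG$ be a finite set of involutions, each of which moves every point by at most one edge. The main example is $\Sigma_0$. The \textit{label} of an edge is the set of those $s\in\Sigma$ which swap its ends. A \textit{segment} is the sequence of labels $V=e_1\cdots e_l$, $l\geq1$, along some directed path without backtracking. We number its vertices $0,\dots,l$ and write $\tilde V$ for its reverse. The next definition and lemma are adapted from \cite{BNZ}.

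\begin{defi}
Let $w=(s_1,\dots,s_n)$ be a word in $\Sigma$. We say that a time $t$ \textit{starts a traverse} of $V$ if a point placed at vertex $0$, and moved successively by $s_t,s_{t+1},\dots,s_n$, crosses the first edge at once and reaches vertex $l$ before returning to $0$. This depends only on the labels. Let $N_w(V)$ be the number of such times, and let $\delta(V)\leq1$ be the supremum of $N_w(V)/|w|$ over all nonempty words.
\end{defi}

The \textit{trajectory} of $p$ is the sequence $p,s_1p,s_2s_1p,\dots,s_n\cdots s_1p$. Because the generators are bijections, a trajectory is determined by its position at any one time.

\begin{lem}\label{lem:contract}
Suppose that a segment $V'$ contains three segments $V\chi_i\tilde V$, $i=1,2,3$, and that each element of $\Sigma$ belongs to an even number of the labels $\chi_1,\chi_2,\chi_3$. Then $\delta(V')\leq\frac23\delta(V)$.
\end{lem}
\begin{proof}
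Fix $w$ and put $W_i=V\chi_i\tilde V$. Choose a path labelled $V'$ and a subpath labelled $W_i$. Every traverse of the path contains a traverse of the subpath. The latter determines the trajectory, and hence the former, which begins at the last previous departure from the initial vertex. So $N_w(V')\leq N_w(W_i)$.

Let $l$ be the length of $V$, and fold $W_i$ onto $V$ by $v\mapsto\min(v,2l+1-v)$. Let $t$ be a time which starts a traverse of at least one $W_i$. Start a point at vertex $0$ of each of the three segments at time $t$. The three folded positions agree until they first return to $0$, since crossing the middle edge does not change the folded position. In particular, $t$ starts a traverse of $V$.

Let $n_i$ be the number of steps during this period at which the folded position is $l$ and the generator applied lies in $\chi_i$. Then $t$ starts a traverse of $W_i$ if and only if $n_i$ is odd. Since $n_1+n_2+n_3$ is even, this happens for at most two values of $i$. Therefore $3N_w(V')\leq\sum_iN_w(W_i)\leq2N_w(V)$.
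\end{proof}

\begin{prop}\label{prop:growth}
Suppose that every directed path with $R$ edges contains the segment $V$. Then the growth function of $\langle\Sigma\rangle$ satisfies
$$\log\gamma(n)\leq K\big(R+\delta(V)\,n\big)\log(n+1)\qquad(n\geq1),$$
where $K$ depends only on the total number $d$ of intervals of continuity of the elements of $\Sigma$.
\end{prop}
\begin{proof}
Let $w$ be a word of length at most $n$. If its product is discontinuous at $p$, then the trajectory of $p$ meets a discontinuity $q$ of a generator. Fix $q$. On each side of $q$, choose a path labelled $V$ which is directed toward $q$ and lies within distance $R$ of it. A trajectory which starts at distance more than $R$ from $q$ and reaches $q$ must traverse one of these paths. Different trajectories traversing the same path do so with different starting times. Hence the product has at most $D=d(2R+1+2\delta(V)n)$ discontinuities.

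Each translation length of the product is a sum of at most $n$ translation lengths of generators, and there are at most $(n+1)^d$ such sums. Each left endpoint of an interval of continuity differs by such a sum from one of at most $d$ points. An IET is determined by the list of its left endpoints and the corresponding translation lengths. So $\gamma(n)\leq\big(d(n+1)^{2d}\big)^{D+1}$.
\end{proof}

We say that a path \textit{reads} a word $v$ if it begins and ends with an $a$-edge and its $f$-edges spell $v$. By Lemma \ref{lem:words}(2), every directed path with $6M_k$ edges has a subpath which reads $U_k$.

\begin{cor}\label{cor:upper}
There is an absolute constant $K$ with the following property. If $\mu_k,\dots,\mu_{k+6m-1}$ consists of $2m$ repetitions of $\sigma_1,\sigma_2,\sigma_3$, then
$$\log\gamma_\omega(n)\leq K\big(M_{k+6m}+(2/3)^mn\big)\log(n+1)\qquad(n\geq1).$$
\end{cor}
\begin{proof}
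For $\Sigma=\Sigma_0$, an $a$-edge has label $\{a\}$, and an $f$-edge of index $i$ has label $\chi_i=\{b_j:j\neq i\}$. Each generator lies in none or two of the $\chi_i$. Let $V_l$ be the label sequence of a path which reads $U_l$. A path which reads $U_lx_iU_l$ has label sequence $V_l\chi_i\tilde V_l$. Lemmas \ref{lem:words}(3) and \ref{lem:contract} give $\delta(V_{k+6m})\leq(2/3)^m$. Now apply Proposition \ref{prop:growth}, noting that $d$ is bounded independently of $\omega$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:family}}\label{sec:proofs}

In this section we combine Corollary \ref{cor:upper} with two lower bounds. We will often use the fact that $b_i$ fixes exactly the points of index $i$, and that $ab_l$ acts as $T$ on all points whose index is not $l$.

\begin{lem}\label{lem:notpoly}
No group $G_\omega$ has polynomial growth.
\end{lem}
\begin{proof}
Otherwise $G_\omega$ is virtually nilpotent \cite{Gromov}, and all its subgroups are finitely generated. The stabilizer of $0$ then fixes some interval $J=[0,\varepsilon)$ pointwise.

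Let $q\in J$. Suppose that $g\in G_\omega$ acts as $T^n$ on both $0$ and $q$, and let $i$ be the index of $T^n0$. Then $g^{-1}b_ig$ fixes $0$, so it fixes $q$, and $T^nq$ also has index $i$. For $l\neq i$, the element $ab_lg$ acts as $T^{n+1}$ on both points. By induction, all points of $J$ have the same forward sequence of indices. Some point of $J$ returns to $J$, by Poincar\'e recurrence, so this sequence is periodic. This contradicts Lemma \ref{lem:words}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:exist}, the group is $G_\omega$ for the periodic sequence $\omega=(\sigma_1,\sigma_2,\sigma_3,\dots)$. Let $Z$ be the set of points of $C_k$ with letter $z$. By Lemma \ref{lem:renorm}, the sets $T^tZ$ with $0\leq t<|\Phi_k(z)|$ are disjoint in $C_0$. Hence $|\Phi_k(z)|\leq1/|Z|$, and $M_k=O(\theta^{-k})$.

Given $n$, let $m$ be the least integer with $(\frac32\theta^{-6})^m\geq n$. Then $(2/3)^mn\leq\theta^{-6m}=O(n^\alpha)$, where
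$$\alpha=\frac{\log\theta^{-6}}{\log(\frac32\theta^{-6})}=0.9168\ldots$$
Corollary \ref{cor:upper} with $k=0$ gives $\log\gamma_\omega(n)=O(n^\alpha\log n)=O(n^{0.92})$. The growth is not polynomial by Lemma \ref{lem:notpoly}.
\end{proof}

The following elementary lemma will be used again in Section \ref{sec:fp}.

\begin{lem}\label{lem:chain}
Let $u,g_1,\dots,g_r$ be elements of a group $H$. Suppose that for each $i\leq r$ there is an $H$-set with a point $o$ such that $u$ fixes $g_j\cdots g_1o$ for $1\leq j<i$, but not for $j=i$. Then the $2^r$ elements $u^{\varepsilon_r}g_r\cdots u^{\varepsilon_1}g_1$, $\varepsilon_j\in\{0,1\}$, are distinct.
\end{lem}
\begin{proof}
Take two exponent vectors, and let $i$ be the last place where they differ. Cancel the factors with larger subscripts and apply what remains to the point $o$ given for $i$. The results are $g_i\cdots g_1o$ and $ug_i\cdots g_1o$, which are different.
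\end{proof}

\begin{lem}\label{lem:fast}
If $\mu_k=\cdots=\mu_{k+m-1}=\tau_1$, then $\gamma_\omega(3^{k+1}r)\geq2^r$ for all $r\leq m$.
\end{lem}
\begin{proof}
Let $Q=\Phi_k(y_1)$, let $l$ be the index of its first letter, and choose $l'\neq l$. The word $\Psi_{k+m}(x_{l'})=\Psi_k(y_1^mx_{l'}y_1^m)$ contains $Q^mx_{l'}$. By Lemma \ref{lem:words}, some point $p_0$ has a forward itinerary beginning with $Q^mx_{l'}$. Put $p_t=T^{t|Q|}p_0$.

There is an element $g\in G_\omega$ of length at most $2|Q|$ which acts as $T^{|Q|}$ on every point whose forward itinerary begins with $Q$. Thus $gp_t=p_{t+1}$ for $t<m$. The element $b_l$ fixes $p_0,\dots,p_{m-1}$ and moves $p_m$. Apply Lemma \ref{lem:chain} with $u=b_l$, all $g_j=g$, and $o=p_{m-i}$. We get $2^r$ elements of length at most $(2|Q|+1)r\leq3^{k+1}r$.
\end{proof}

We now alternate periods of fast and slow growth, as in \cite{Grigorchuk}. The use of a direct product in part (2) follows Erschler \cite{Erschler}.

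\begin{proof}[Proof of Theorem \ref{thm:family}]
We first observe the following.
\begin{enumerate}
\item[(S)] Given a finite sequence of moves and a number $N$, we can append a positive number of repetitions of $\sigma_1,\sigma_2,\sigma_3$ and find $n\geq N$ such that $\log\gamma_\omega(n)\leq n^{0.95}$ for every admissible continuation $\omega$.
\end{enumerate}
Indeed, let the sequence have length $k$. Append $2m$ repetitions and put $n=\lceil(3^7/2)^m\rceil$. Corollary \ref{cor:upper} gives $\log\gamma_\omega(n)\leq K(3^k+2)3^{6m}\log(n+1)$. Since $3^{6m}\leq n^{0.943}$, any large $m$ will do.

Suppose that (S) is used infinitely often in building $\omega$, with $N\to\infty$. Then $\omega$ is admissible. The limit of $\frac1n\log\gamma_\omega(n)$, which exists by submultiplicativity, is zero. So $G_\omega$ has intermediate growth by Lemma \ref{lem:notpoly}.

(1) We build a binary tree of finite sequences. At stage $s$, duplicate each of the current sequences, and then treat each ordered pair $(\pi,\pi')$ of different nodes in turn, as follows. Let $k$ be the current length of $\pi$. Extend $\pi'$ by (S), with $n\geq s$ so large that $r=\lfloor n/(3^{k+1}s)\rfloor$ satisfies $2^r>\exp(n^{0.95})$. Append $r$ copies of $\tau_1$ to $\pi$. By Lemma \ref{lem:fast}, any admissible continuations $\omega$ of $\pi$ and $\omega'$ of $\pi'$ satisfy
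$$\gamma_\omega(3^{k+1}r)\geq2^r>\gamma_{\omega'}(n)\geq\gamma_{\omega'}(s\cdot3^{k+1}r).$$
Two different infinite branches are treated in both orders at every large stage. So their growth functions are incomparable.

(2) Choose $\nu(k)$ so that $2^{\lfloor n/3^{k+1}\rfloor}\geq\varphi(n)$ for all $n\geq\nu(k)$. We build two sequences $\omega,\omega'$ by extending them alternately. At step $s$, let $k_s$ be the length of the one to be extended, so that the other has length $k_{s+1}$. Append $m_s=\max(s,\nu(k_{s+1}))$ copies of $\tau_1$, and then apply (S) with $N=s$. By Lemma \ref{lem:fast}, the corresponding growth function is at least $\varphi(n)$ for $\nu(k_s)\leq n\leq m_s$. These ranges cover all $n\geq\nu(k_1)$. Hence $G_\omega\times G_{\omega'}$ has the required growth. It embeds in $\GG$, with the factors acting on the two halves of $[0,1)$.
\end{proof}

\section{A Simple Group}\label{sec:simple}

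In this section we prove Theorem \ref{thm:simple}. Throughout, $G$ is the group of Theorem \ref{thm:main}.

Suppose that $G$ acts on a Cantor set. If $g\in G$ and $W$ is a clopen set disjoint from $gW$, let $t(g,W)$ be the involution which acts as $g$ on $W$, as $g^{-1}$ on $gW$, and trivially elsewhere. Nekrashevych's \textit{alternating full group} $\mathsf A$ is a subgroup of the group generated by these involutions. He proved that if the action is minimal and expansive, then $\mathsf A$ is simple and finitely generated \cite[Theorems 1.1 and 1.2]{Nek2}. It has the same orbits as $G$, so it is infinite. We will find an action for which $\mathsf A$ embeds in $\GG$ and has small growth.

Let $\Omega$ be the closure of the set of itineraries. It is a minimal subshift by Lemma \ref{lem:words}. Let $\bar\Omega$ be its image under the map which replaces $x_1,x_2,x_3$ by a single letter $x$, and let $c:[0,1)\to\bar\Omega$ be the resulting coding. If $\bar\Omega$ were one periodic orbit, then the frequency of $y_1$ would be rational and equal to $|Y_1|=\theta$. Since $\theta$ is irrational, $\bar\Omega$ is a Cantor set without periodic points.

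The dihedral group $\langle a,f\rangle$ acts on both subshifts, with $T$ acting as the shift and $f$ as reversal about the origin. Let $\xi\in\bar\Omega$ be the point which is the image of $U_kx_iU_k$ around the origin for every $k$. It is fixed by $f$.

\begin{lem}\label{lem:factor}
There is a minimal expansive action of $G$ on $\bar\Omega$ for which $c$ is equivariant.
\end{lem}
\begin{proof}
Let $b_i$ act on $\Omega$ as the identity if the letter at the origin has index $i$, and as $f$ otherwise. The itinerary map is equivariant and has dense image, so this defines an action of $G$ on $\Omega$.

Suppose that two points of $\Omega$ have the same image in $\bar\Omega$ but different letters at the origin. By compactness, each is a shift of the image under $\mu_0=\sigma_j$ of a limit of itineraries of $C_1$. The blocks $\sigma_j(z)$ end precisely at the letters $y_j$. So the two points are cut into blocks at the same places, and corresponding blocks either coincide or have the form $x_iy_j$ and $x_{i'}y_j$. The origin must be at the start of blocks of the second kind. Thus the two preimages again differ at the origin and agree once the $x_i$ are identified. Repeating the argument, we see that for every $k$ the origin is at the start of a block $\Phi_k(x_i)$. Hence the common image is $\xi$.

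Since $f\xi=\xi$, it follows that each $b_i$ descends to $\bar\Omega$. It is continuous there because $\Omega\to\bar\Omega$ is a quotient map. Given any two points of $\Omega$, we can choose $l$ different from both of their indices at the origin, and then $b_l$ acts as $f$ on both. So for any two points of $\bar\Omega$ and any $n\in\mathbb Z$, some element of $G$ acts as $T^n$ on both. The action of $G$ therefore inherits minimality and expansiveness from the shift.
\end{proof}

For $s\in\Sigma_0$ and an $s$-invariant clopen set $O\subseteq\bar\Omega$, let $s_O$ act as $s$ on $c^{-1}(O)$ and trivially elsewhere. Since $c^{-1}(O)$ is a finite union of half-open intervals, $s_O$ is an IET. Let $\hat G\leq\GG$ be generated by all the $s_O$. As $c$ has dense image, $\hat G$ acts on $\bar\Omega$, with $s_O$ acting as $s$ on $O$ and trivially elsewhere.

\begin{lem}\label{lem:embed}
The action of $\hat G$ on $\bar\Omega$ is faithful, and its image contains every $t(g,W)$.
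\end{lem}
\begin{proof}
A nontrivial element of $\hat G$ agrees on a set of positive measure with some $d\neq1$ in $\langle a,f\rangle$. If it acts trivially on $\bar\Omega$, then $c^{-1}(\operatorname{Fix}d)$ has positive measure. Nontrivial powers of the shift have no fixed points, so $d$ is a reflection. A point fixed by two different reflections would be periodic, so the sets $T^n(\operatorname{Fix}d)$ are pairwise disjoint. This is impossible, since $T$ preserves Lebesgue measure.

For the second claim, fix $\eta\in W$. By compactness, it is enough to obtain $t(g,W')$ for all clopen sets $W'$ in some neighborhood of $\eta$. Write $g=s_n\cdots s_1$ with $s_i\in\Sigma_0$. Choose a point $\zeta\in G\eta$ which is not on the trajectory of $\eta$, and a shortest word $h=r_m\cdots r_1$ with $h\eta=\zeta$.

Replace each $s_i$ by $(s_i)_O$, where $O$ is a small invariant neighborhood of the positions of $\eta$ before and after the $i$th step. This gives $g'\in\hat G$ which agrees with $g$ near $\eta$ and is trivial near $\zeta$. In the same way we get $h'\in\hat G$ which agrees with $r_m\cdots r_2$ near $r_1\eta$ and is trivial near $\eta$.

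For $W'$ close to $\eta$, the involution $t(r_1,W')$ is a generator of $\hat G$. Its conjugate by $h'$ is $t(h,W')$. The conjugate $t'$ of $t(h,W')$ by $g'$ swaps $gW'$ and $hW'$ by means of $hg^{-1}$. Finally, $t'\,t(h,W')\,t'=t(g,W')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
By the two lemmas, $\hat G$ contains an infinite finitely generated simple group $\mathsf A$. Such a group is not virtually nilpotent, so its growth is not polynomial. It lies in the group generated by a finite set $\Sigma$ of maps $s_O$, and Section \ref{sec:count} applies to $\Sigma$.

Choose $r$ such that, for each set $O$ involved, whether $c(p)\in O$ is determined by the letters within $r$ edges of $p$, with the $x_i$ identified. Let $k$ be large. Take a path which reads $U_kx_iU_k$ and delete $r$ edges at each end. The labels of what remains are determined by the word, are symmetric about the middle edge, and depend on $i$ only at that edge. So they form a segment $V_k\chi_i\tilde V_k$, where
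$$\chi_i=\{(b_l)_O\in\Sigma:\ l\neq i,\ \xi\in O\}.$$
Each element of $\Sigma$ lies in none or two of the $\chi_i$.

The word $U_{k+6}$ contains the three words $U_kx_iU_k$, so $V_{k+6}$ contains the three segments $V_k\chi_i\tilde V_k$. Lemma \ref{lem:contract} gives $\delta(V_{6m})=O((2/3)^m)$. Every directed path with $6M_{6m+6}=O(\theta^{-6m})$ edges contains $V_{6m}$. Applying Proposition \ref{prop:growth}, with $m$ chosen as in the proof of Theorem \ref{thm:main}, we get $\log\gamma(n)=O(n^{0.92})$ for $\langle\Sigma\rangle$, and hence for $\mathsf A$.
\end{proof}

\section{Finitely Presented Subgroups}\label{sec:fp}

In this section we prove Theorem \ref{thm:fp}. The starting point is that a finitely presented group acts on any labelled graph which looks locally like one of its orbits. Versions of this idea were used by Matui for topological full groups \cite{Matui}, and by Dahmani, Fujiwara and Guirardel to prove that finitely presented subgroups of $\GG$ are residually finite \cite{DFG1}. We use it to splice together the orbits on the two sides of a discontinuity.

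Let $I=\{p^+:0\leq p<1\}\cup\{p^-:0<p\leq1\}$, ordered in the natural way with $p^-<p^+$. This space is compact in the order topology, and the clopen intervals $[p^+,q^-]$ with $p<q$ form a basis. The group $\GG$ acts on $I$ by homeomorphisms, using limits from the right at $p^+$ and from the left at $p^-$. The next lemma is a form of Imanishi's theorem (compare \cite{DFG2}).

\begin{lem}\label{lem:imanishi}
If $G\leq\GG$ is finitely generated and $J\subseteq I$ is a nonempty clopen interval, then $GJ$ is a union of finitely many translates $gJ$.
\end{lem}
\begin{proof}
It is enough to show that the open set $U=GJ$ is closed. Call the maximal intervals of $U$ its components. Cut them into pieces at the discontinuities of a finite symmetric generating set. Only finitely many components are cut, and each piece has positive length. Let $\varepsilon>0$ be a lower bound for the lengths of $J$ and of the pieces of the components which are cut. Each generator translates each piece into a component. By induction on the length of $g$, every point of $gJ$ lies in a piece of length at least $\varepsilon$. So there are finitely many components, and the invariant set $\overline U\setminus U$ is finite.

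Suppose that it contains a point $z$. The orbit of $z$ is finite and misses $J$. Take one-sided neighborhoods of its points, all of the same length, so small that they miss $J$ and the generators translate them. Their union is invariant and misses $J$, so it misses $U$. This contradicts $z\in\overline U$.
\end{proof}

For the rest of the section, $G\leq\GG$ is not virtually abelian, and $H$ is a finitely presented group which maps onto $G$. Fix a finite symmetric generating set $S$ of $H$ and a presentation with relators of length at most $\rho$. We view each $H$-set as a graph, with an edge labelled $s$ from $v$ to $sv$.

\begin{lem}\label{lem:ends}
There are two $H$-orbits $\Gamma,\Gamma'\subset I$, an infinite connected set $E\subseteq\Gamma$, a point $z\in E$ and a word $u$ with the following properties.
\begin{enumerate}[(1)]
\item The set $\partial E$ of edges with exactly one end in $E$ is finite.
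\item The $(\rho+1)$-neighborhood of $E$ can be identified, as a labelled graph, with the $(\rho+1)$-neighborhood of a subset of $\Gamma'$, which we also call $E$.
\item The word $u$ fixes $z$ in $\Gamma$ and moves $z$ in $\Gamma'$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $D$ be the set of $p\in(0,1)$ for which $p^+$ and $p^-$ have different stabilizers. The fixed set of an element of $G$ is a finite union of half-open intervals with endpoints in $D\cup\{0,1\}$. So an element of $G$ is determined by its values on $D\cup\{0\}$. The image of a given point under a word of length $n$ has only polynomially many possible values. If $D$ were finite, $G$ would have polynomial growth, and it would be virtually abelian by \cite{Gromov,Novak}. Hence $D$ is infinite.

Let $F$ consist of $0$ and the discontinuities of the generators. For $p\in[0,1)\setminus F$ we have $s(p^\pm)=(sp)^\pm$ for all $s\in S$. Therefore $D$ lies in the union of the finitely many orbits in $[0,1)$ which meet $F$. Remove from this union all points within distance $\rho+1$ of $F$. Finitely many connected components remain, so an infinite one, $E$, contains a point $p\in D$.

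The $(\rho+1)$-neighborhood of $E$ misses $F$, so the maps $q\mapsto q^+$ and $q\mapsto q^-$ commute with the generators on it. Some word $u$ fixes exactly one of $p^+$ and $p^-$. Let $\Gamma$ be the orbit of that point and $\Gamma'$ the orbit of the other.
\end{proof}

Choose a finite connected set $E_0\subset E$ which contains $z$ and every vertex of $E$ incident to $\partial E$. Let $W$ be the finite set consisting of $E_0$, all vertices within distance $\rho$ of an end of an edge of $\partial E$, and all vertices of $E$ on the path of $u$ from $z$ in $\Gamma'$. We regard $W$ as a subset of both $\Gamma$ and $\Gamma'$. Let $B$ be a ball in $\Gamma$, with center $z$ and radius $r$, which contains $W$ and the loop of $u$ at $z$.

A \textit{copy} of $W$ in an $H$-set is an injection $\iota$ such that $\iota(sv)=s\iota(v)$ whenever $v,sv\in W$. Copies of $B$ are defined likewise. To \textit{switch} two disjoint copies $\iota,\iota'$ of $W$ is to redefine
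$$s\,\iota(v)=\iota'(sv),\qquad s\,\iota'(v)=\iota(sv)$$
whenever exactly one of $v,sv$ lies in $E$.

\begin{lem}\label{lem:switch}
Suppose that we switch any number of pairs of copies of $W$ in an $H$-set, all of these copies being disjoint.
\begin{enumerate}[(1)]
\item The result is an $H$-set.
\item If a switched pair $\iota,\iota'$ extends to disjoint copies of $B$ which meet no other switched copy, then $u$ fixes $\iota(z)$.
\item Suppose that $\Gamma'$ is one of the orbits, that $W\subset\Gamma'$ is switched with a copy $\iota$ in another orbit, and that $\Gamma'$ meets no other switched copy. Then $u$ moves $\iota(z)$.
\end{enumerate}
\end{lem}
\begin{proof}
The new maps $s$ and $s^{-1}$ are still inverse to each other. A path in $W$ lifts to a path in the new graph which changes from one copy to the other each time it crosses $\partial E$. A closed path crosses $\partial E$ an even number of times, so its lifts are closed. Now consider the path of a relator in the new graph. If it uses no altered edge, it is closed. If it does use one, then by the choice of $W$ it is a lift of the path of that relator in $W$, and again it is closed. This proves (1). The same lifting argument, applied to the loop of $u$ in $B$, proves (2).

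In (3), the path of $u$ from $\iota(z)$ is obtained from its path from $z$ in $\Gamma'$ by replacing each vertex $v\in E$ with $\iota(v)$. So it is not closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fp}]
We first find many copies of $B$ in $\Gamma$. Let $J$ be a clopen interval containing $z$ on which every word of length at most $r+1$ is a translation. Two such words agree at one point of $J$ if and only if they agree on $J$. So for $z'\in J\cap\Gamma$, the map $hz\mapsto hz'$, $|h|\leq r$, is a copy of $B$. By Lemma \ref{lem:imanishi}, there is an $R$ such that every vertex of $\Gamma$ is within distance $R$ of such a point $z'$.

Take a limit of geodesics from $z$ to distant points of $E$. This is a geodesic ray $z=v_0,v_1,\dots$ with $v_t\in E$ for $t>r$. Put $M=2R+2r+1$ and $z_0=z$. For $i\geq1$, choose a copy $\iota_i$ of $B$ such that $z_i=\iota_i(z)$ is within distance $R$ of $v_{iM}$. The distances from $z$ to the points of $\iota_i(B)$ differ from $iM$ by at most $R+r$. Hence the sets $\iota_i(B)$ are disjoint from each other and from $B$, and they lie in $E$.

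Next we join $z_{i-1}$ to $z_i$ by a path in $E$. For $i\geq2$, take a shortest path to $v_{(i-1)M}$, follow the ray to $v_{iM}$, and take a shortest path to $z_i$. This path misses $B$, so it lies in $E$. For $i=1$, go inside $E_0$ from $z$ to the last vertex of the ray which lies in $E_0$, and continue in the same way. In both cases, we then stop the path when it first reaches $\iota_i(E_0)$, and finish it with the image under $\iota_i$ of a shortest path to $z$ inside $E_0$.

Let $g_i$ be the word which labels the resulting path. The lengths of the $g_i$ are bounded, and the path of $g_i$ misses $\iota_l(B)$ for all $l>i$. It uses at most one edge of $\iota_i(\partial E)$, namely the one by which it enters $\iota_i(E_0)$. There are two cases.

Suppose first that for every $i$, the path of $g_i$ uses no edge of $\iota_i(\partial E)$. Given $i$, switch $\iota_i$ with $W\subset\Gamma'$ in the $H$-set $\Gamma\sqcup\Gamma'$. The paths of $g_1,\dots,g_i$ are not affected, and neither are the loops of $u$ at $z_1,\dots,z_{i-1}$. But $u$ now moves $z_i$, by Lemma \ref{lem:switch}(3). So Lemma \ref{lem:chain} applies with $o=z$, and $H$ has exponential growth.

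Now suppose that for some $i$, the path of $g_i$ uses an edge of $\iota_i(\partial E)$. Put $g=g_i\cdots g_1$. The path of $g$ from $z$ avoids $\partial E$, crosses $\iota_i(\partial E)$ exactly once, and then runs inside $\iota_i(E_0)$ to $z_i$. Take disjoint copies $\Gamma_0,\Gamma_1,\dots$ of $\Gamma$, and let $z^{(n)}$ be the point $z$ in $\Gamma_n$. In $\Gamma'\sqcup\Gamma_0\sqcup\Gamma_1\sqcup\cdots$, switch $W\subset\Gamma'$ with $W\subset\Gamma_0$, and for each $n\geq0$ switch $\iota_i(W)\subset\Gamma_n$ with $W\subset\Gamma_{n+1}$.

In the new $H$-set we have $gz^{(n)}=z^{(n+1)}$. By Lemma \ref{lem:switch}, $u$ fixes $z^{(n)}$ for $n\geq1$ and moves $z^{(0)}$. So Lemma \ref{lem:chain} applies to $u$ and the constant sequence $g^{-1},g^{-1},\dots$, with the points $z^{(1)},z^{(2)},\dots$ in the role of $o$. Again $H$ has exponential growth.
\end{proof}

\begin{thebibliography}{99}

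\bibitem{AR} P. Arnoux and G. Rauzy, \textit{Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$}, Bull. Soc. Math. France \textbf{119} (1991).

\bibitem{AY} P. Arnoux and J.-C. Yoccoz, \textit{Construction de diff\'eomorphismes pseudo-Anosov}, C. R. Acad. Sci. Paris \textbf{292} (1981).

\bibitem{BNZ} L. Bartholdi, V. Nekrashevych and T. Zheng, \textit{Growth of groups with linear Schreier graphs}, arXiv:2205.01792.

\bibitem{Bernazzani} D. Bernazzani, \textit{Most interval exchanges have no roots}, arXiv:1602.02613.

\bibitem{CM} T. Coulbois and M. Minervino, \textit{Tree substitutions and Rauzy fractals}, arXiv:1711.03535.

\bibitem{DFG1} F. Dahmani, K. Fujiwara and V. Guirardel, \textit{Free groups of interval exchange transformations are rare}, Groups Geom. Dyn. \textbf{7} (2013).

\bibitem{DFG2} F. Dahmani, K. Fujiwara and V. Guirardel, \textit{Solvable groups of interval exchange transformations}, arXiv:1701.00377.

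\bibitem{Erschler} A. Erschler, \textit{On degrees of growth of finitely generated groups}, Funct. Anal. Appl. \textbf{39} (2005).

\bibitem{Gouezel} S. Gou\"ezel, \textit{Almost every pair of interval exchange transformations does not generate a free group}, arXiv:2610.29993.

\bibitem{Grigorchuk} R. Grigorchuk, \textit{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984).

\bibitem{GV} R. Grigorchuk and Y. Vorobets, \textit{Thue--Morse sequence and groups of intermediate growth}, arXiv:2605.30605.

\bibitem{Gromov} M. Gromov, \textit{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981).

\bibitem{GL} N. Guelman and I. Liousse, \textit{Some elementary amenable subgroups of interval exchange transformations}, arXiv:2601.23054.

\bibitem{JMMS} K. Juschenko, N. Matte Bon, N. Monod and M. de la Salle, \textit{Extensive amenability and an application to interval exchanges}, Ergodic Theory Dynam. Systems \textbf{38} (2018).

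\bibitem{LBMB} A. Le Boudec and N. Matte Bon, \textit{A commutator lemma for confined subgroups and applications to groups acting on rooted trees}, arXiv:2006.08677.

\bibitem{MatteBon} N. Matte Bon, \textit{Topological full groups of minimal subshifts with subgroups of intermediate growth}, J. Mod. Dyn. \textbf{9} (2015).

\bibitem{Matui} H. Matui, \textit{Some remarks on topological full groups of Cantor minimal systems}, Internat. J. Math. \textbf{17} (2006).

\bibitem{Nek1} V. Nekrashevych, \textit{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. \textbf{187} (2018).

\bibitem{Nek2} V. Nekrashevych, \textit{Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems \textbf{39} (2019), arXiv:1511.08241.

\bibitem{Novak} C. Novak, \textit{Discontinuity-growth of interval-exchange maps}, J. Mod. Dyn. \textbf{3} (2009).

\bibitem{Viana} M. Viana, \textit{Ergodic theory of interval exchange maps}, Rev. Mat. Complut. \textbf{19} (2006).

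\end{thebibliography}

\end{document}
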